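\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathit{KK}}
\newcommand{\kkE}{\mathit{KK}_{\mathcal{E}}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\ku}{\mathit{ku}}
\newcommand{\ksix}{K_{\mathrm{six}}}
\newcommand{\hsix}{H_{\mathrm{six}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\BE}{\mathcal{B}_{\mathcal{E}}}
\newcommand{\DE}{\mathcal{D}_{\mathcal{E}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Rt}{R_{\mathrm{top}}}
\newcommand{\Ra}{R_{\mathrm{alg}}}
\newcommand{\fg}{\mathrm{fg}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
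\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{An algebraic model for Kirchberg's ideal-related $\kk$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KK-theory, UCT, algebraic triangulated category}
\subjclass[2020]{Primary: 46L35, 19K35. Secondary: 18G80, 55P43}

\begin{abstract}
Bonkat's universal coefficient theorem determines the ideal-related $\kk$-groups of $C^*$-algebras with one specified ideal only up to an extension, which by work of Eilers, Restorff and Ruiz need not split. We compute these groups together with the Kasparov product: on the bootstrap class, $\kk$-theory with one ideal is equivalent as a triangulated category to the homotopy category of extensions of $2$-periodic complexes of countable free abelian groups. The ordinary bootstrap category and the derived category of the complex $K$-theory spectrum are likewise algebraic, which was known after localisation at an odd prime. We obtain algebraic models over many other finite spaces, and over all of them after inverting finitely many primes. We also exhibit finite spaces over which there is no algebraic model.
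\end{abstract}
\maketitle

\section{Introduction}

Kirchberg's ideal-related $\kk$-theory classifies the stable, separable, nuclear, $\mathcal O_\infty$-absorbing $C^*$-algebras and the isomorphisms between them (\cite{Kir}, \cite{Gab}). To apply this classification one has to compute the bivariant groups, and to describe automorphisms one also has to compute the Kasparov product. For simple algebras in the bootstrap category $\cN$, the first task is carried out by the split Universal Coefficient Theorem (UCT) of Rosenberg and Schochet (\cite{RS}). When the $K$-theory is finitely generated, the second is carried out by the multicoefficient theorem of Dadarlat and Loring (\cite{DL}). With one specified ideal, the basic tool is the following.

\begin{theorem}[Bonkat's UCT, \cite{Bon}]\label{thm:bonkat}
For extensions $e_1,e_2$ of separable, nuclear $C^*$-algebras in $\cN$ there is a natural short exact sequence
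\[
\Ext^1(\ksix(e_1),\ksix(Se_2))\hookrightarrow \kkE(e_1,e_2)\twoheadrightarrow\Hom(\ksix(e_1),\ksix(e_2)),
\]
where $\ksix$ is the six term exact sequence and $\Hom$ and $\Ext^1$ are taken among cyclic six term complexes. Every lift of an isomorphism is invertible.
\end{theorem}

Eilers, Restorff and Ruiz showed in \cite{ERR1} that this sequence need not split, so that its outer terms do not even give $\kkE(e_1,e_2)$ as an abelian group. They also showed that adding finite coefficients to $\ksix$ does not suffice to classify automorphisms. This left the problems of computing $\kkE$ and of finding an invariant which does classify morphisms. They solved both in \cite{ERR2} for extensions with finitely generated $K$-theory, zero exponential map and free $K_1$-group of the quotient.

We solve these problems by replacing the six term sequence with chain complexes which have it as their homology. Let $\BE$ be the $\kkE$-category of the extensions in Theorem~\ref{thm:bonkat}. Let $\DE$ be the category whose objects are the short exact sequences
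\[
c\colon C_0\hookrightarrow C_1\twoheadrightarrow C_2
\]
of $\Z/2$-graded chain complexes of countable free abelian groups. A morphism $c\to c'$ is an even chain map $C_1\to C_1'$ sending $C_0$ into $C_0'$, modulo chain homotopies sending $C_0$ into $C_0'$. Write $\hsix(c)$ for the six term exact sequence in homology.

\begin{theorem}\label{thm:main}\
\begin{enumerate}[\upshape(1)]
\item There is an equivalence of triangulated categories $\Phi\colon\BE\to\DE$ with $\hsix\circ\Phi\cong\ksix$. Consequently
\[
\kkE(e_1,e_2)\cong\DE(c_1,c_2)
\]
for any $c_1,c_2$ with $\hsix(c_i)\cong\ksix(e_i)$, and the Kasparov product corresponds to composition of chain maps.
\item The bootstrap category in $\kk$ is equivalent as a triangulated category to the homotopy category of $\Z/2$-graded complexes of countable free abelian groups. The derived categories of the ring spectrum $\KU$ and of the graded ring $\pi_*\KU=\Z[u^{\pm1}]$ are equivalent as triangulated categories.
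\end{enumerate}
\end{theorem}

Combined with Kirchberg's theorem, part (1) classifies morphisms between extensions of Kirchberg algebras; see Proposition~\ref{prop:aut}.

Part (2) settles a question with a history of its own. A triangulated category is \emph{algebraic} if it is equivalent to the stable category of a Frobenius category, as homotopy categories of complexes are. Methods of Bousfield and Franke (\cite{Bou}, \cite{Fra}) give an equivalence between the two derived categories in (2) with no control over exact triangles; see \cite{Pat1}. Patchkoria obtained a triangulated equivalence after localisation at an odd prime (\cite{Pat2}), leaving open the prime $2$ and the integral statement. The general algebraicity theorem of Patchkoria and Pstr\k{a}gowski (\cite{PP}) requires the grading to be sparse in comparison with the homological dimension. It reaches neither the triangles in (2) nor the underlying category in (1).

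The same question arises for the bootstrap category $\cB(X)$ of Meyer and Nest over any finite $T_0$-space $X$. Bentmann gave a rational algebraic model (\cite{BenT}), and showed that the usual obstruction to being algebraic, Schwede's $n$-order, detects nothing (\cite{Ben}). We compare $\cB(X)$ with the derived category $\cD(X)$ of $\Z/2$-graded complexes of countable modules over the incidence ring of $X$. Below, the subscript $\fg$ means finitely generated $K$-theory or homology, and $\cB(X;\Lambda)$ and $\cD(X;\Lambda)$ consist of the objects for which these groups are modules over a subring $\Lambda\subseteq\Q$. The remaining terms are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:finite}
Let $X$ be a finite $T_0$-space of dimension $d$.
\begin{enumerate}[\upshape(1)]
\item If $X$ is of Dynkin type, then $\cB(X)\simeq\cD(X)$.
\item If $X$ is a unique path space, then $\cB(X)_\fg\simeq\cD(X)_\fg$.
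\item If $d\le2$, then $\cB(X)_\fg$ and $\cD(X)_\fg$ map to a common category by full, essentially surjective functors which reflect isomorphisms. In particular, their isomorphism classes correspond bijectively.
\item If $m=\lfloor d/2\rfloor+2$ and $\Lambda=\Z[1/m!]$, then $\cB(X;\Lambda)\simeq\cD(X;\Lambda)$ as triangulated categories.
\end{enumerate}
All these functors preserve $K$-theory. On the other hand:
\begin{enumerate}[\upshape(1)]\setcounter{enumi}{4}
\item For every prime $p$ there is a space $X$ of dimension $2p+1$ such that $\cB(X;\Lambda)$ is not algebraic whenever $1/p\notin\Lambda$. In particular, $\cB(X)$ is not algebraic.
\end{enumerate}
\end{theorem}

Part (1) covers the accordion spaces, which are the connected spaces over which filtrated $K$-theory satisfies a UCT (\cite{MN2}, \cite{BK}). Over unique path spaces the objects of $\cB(X)$ were classified by Bentmann and Meyer (\cite{BM}); part (2) determines the morphisms and their products. For finitely generated $K$-theory, (1) and (2) cover all spaces with at most four points. We do not claim that the equivalences in (1) and (2) are triangulated.

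Our method is to adjoin a free variable $t$ of degree $2$ to connective $K$-theory. The resulting ring spectrum maps both to $\KU$ and to $\Z[u^{\pm1}]$, and $t$ becomes the periodicity element in each. A ring of matrices over it, triangular modulo $t$, then has the same $\pi_0$ and $\pi_1$ as the endomorphisms of suitable generators on either side. This is enough to recover both categories. The comparison of topology and algebra through a common deformation is in the spirit of \cite{PP}. The generators come from reflection functors, which have also been used in ideal-related $\kk$-theory in \cite{Has}.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be a finite $T_0$-space and let $U_x$ be the smallest open set containing $x$. We order $X$ by $x\le y\Leftrightarrow U_x\subseteq U_y$. Its \emph{dimension} is $d$ if a longest chain has $d+1$ points. It is a \emph{unique path space} if any two points are joined by at most one directed path in the Hasse diagram. The \emph{incidence ring} $\Z X$ is the ring whose right modules are the functors from $X$ to abelian groups; it has finite global dimension. We define $\cD(X)$ as the homotopy category of $\Z/2$-graded complexes of countable projective $\Z X$-modules.

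The category $\cB(X)$ is the triangulated subcategory of $\kk(X)$ generated, allowing countable sums, by the algebras $i_x\C$ consisting of $\C$ placed at $x$. By \cite[\S\S4--5]{MN1} its objects are, up to $\kk(X)$-equivalence, the separable, nuclear $C^*$-algebras over $X$ whose subquotients $A(\{x\})$ lie in $\cN$. We say that a functor \emph{preserves $K$-theory} if it preserves, up to natural isomorphism, the $\Z X$-modules $x\mapsto K_i(A(U_x))$ for $i=0,1$. Here homology or homotopy groups take the place of $K$-groups where appropriate. For the space $[1]=\{0<1\}$ we recover $\BE$ and $\DE$.

We use stable $\infty$-categories as in \cite{HA}. We write $\map(-,-)$ for mapping spectra, $[-,-]$ for their $\pi_0$, and $\Mod_R$ and $\Perf_R$ for the right modules and the perfect modules over a ring spectrum $R$. The $\infty$-category $h_m\cC$ is obtained from $\cC$ by killing the homotopy groups of its mapping spaces in degrees $\ge m$. Thus $h\cC=h_1\cC$ is the homotopy category.

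\begin{definition}
The space $X$ is of \emph{Dynkin type} if $\Fun(X,\mathrm{Sp})\simeq\Fun(Q,\mathrm{Sp})$ for a quiver $Q$ of type $A$, $D$ or $E$.
\end{definition}

This holds if the Hasse diagram of $X$ is such a quiver. It also holds for $[1]\times[1]$. Indeed, a commutative square of spectra is the same as a span $Y_1\leftarrow Y_0\to Y_2$ with a map from its pushout $W$ to a spectrum $Y_3$. The span is recovered from $Y_1\to W\leftarrow Y_2$ by pullback, so squares are equivalent to diagrams of shape $D_4$.

From now on until Section~\ref{sec:examples} we fix a prime $p$ and put
\[
n=2p-2,\qquad \Lambda=\Z[1/(p-1)!].
\]
The main case is $p=2$, where $n=2$ and $\Lambda=\Z$. Odd primes are needed only for Theorem~\ref{thm:finite}(4). Let $\Rt$ be the localisation of $\KU$ with $\pi_0=\Lambda$, and let $\Ra$ be the ring spectrum of the differential graded ring $\Lambda[u^{\pm1}]$, with $|u|=2$ and zero differential. The letter $R$ stands for either of them, so $\pi_*R=\Lambda[u^{\pm1}]$. Let $\cC_R(X)\subseteq\Fun(X,\Mod_R)$ consist of the diagrams with countable homotopy groups.

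The first half of the next lemma is essentially the embedding theorem of \cite{Ben}.

\begin{lemma}\label{lem:spectra}
There are triangulated equivalences $\cB(X;\Lambda)\simeq h\cC_{\Rt}(X)$ and $\cD(X;\Lambda)\simeq h\cC_{\Ra}(X)$ which preserve $K$-theory. The same holds for any subring $\Lambda\subseteq\Q$.
\end{lemma}

\begin{proof}
Modules over a localisation form a full subcategory, so we may take $\Lambda=\Z$. Operator $K$-theory lifts to a homotopy invariant, stable functor $\mathbf K$ with values in $\Mod_{\KU}$, which sends extensions to fibre sequences and preserves countable sums (see \cite{LN}). By the universal property of $\kk(X)$ (\cite[\S3]{MN1}), the assignment $A\mapsto(x\mapsto\mathbf K(A(U_x)))$ induces a functor $\kk(X)\to h\cC_{\Rt}(X)$. It preserves mapping cone triangles and countable sums. It sends $i_x\C$ to the diagram corepresenting evaluation at $x$, and $\kk_*(X;i_x\C,A)\cong K_*(A(U_x))$. Hence it is fully faithful on $\cB(X)$. Every countable diagram is built from the corepresenting ones by countable sums and cones, so it is essentially surjective.

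The category $h\Fun(X,\Mod_{\Ra})$ is the derived category of $\Z/2$-graded complexes of $\Z X$-modules (\cite{Shi}). Since $\Z X$ has finite global dimension, an acyclic complex of projectives has projective cycles and is contractible. So the derived category is the homotopy category of complexes of projectives, and its countable part is $\cD(X)$.
\end{proof}

Fix a connective $E_\infty$-ring $\bb$ with an $E_\infty$-map $\bb\to\Rt$ such that
\[
\pi_0\bb=\Lambda,\qquad \pi_j\bb=0\quad(0<j<n).
\]
For $p=2$ we take $\bb=\ku$. For odd $p$, the first higher homotopy group of the sphere spectrum with $(p-1)!$ inverted is $\pi_{n-1}=\Z/p$. We kill it by one $E_\infty$-cell, and the unit map to $\Rt$ extends because $\pi_{n-1}\Rt=0$. The truncation $\bb\to H\Lambda$ makes $\Ra$ a $\bb$-algebra as well. Unadorned tensor products are over $\bb$.

Let $\bb[t]=\bigoplus_{i\ge0}\Sigma^{2i}\bb$ be the free $E_1$-algebra over $\bb$ on a class $t$ of degree $2$. Let $I$ be the fibre of the augmentation $\bb[t]\to\bb$, $t\mapsto0$. For both choices of $R$ there is a $\bb$-algebra map $\bb[t]\to R$ with $t\mapsto u$, and it induces
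\begin{equation}\label{eq:range}
\pi_j\bb[t]\cong\pi_jR\quad(-1\le j\le n-1),\qquad \pi_jI\cong\pi_jR\quad(1\le j\le n+1).
\end{equation}

The central construction uses spectral categories, that is, ring spectra with several objects (\cite{SS}). Homotopy pullbacks of spectral categories with the same objects are formed entry by entry.

\begin{definition}\label{def:gamma}
Let $\mathcal S$ be a family of compact objects of $\Fun(X,\Mod_\bb)$ with a \emph{height} function $\hgt\colon\mathcal S\to\Z$. Let $E$ be the spectral category with objects $\mathcal S$ and $E(P,P')=\map(P,P')$. Let $E^{\le}$ be the subcategory obtained by replacing the entries with $\hgt P>\hgt P'$ by zero. Using the augmentation, form the homotopy pullback
\[
\Gamma=E^{\le}\times_E(E\otimes\bb[t]).
\]
\end{definition}

Thus $\Gamma(P,P')$ is $E(P,P')\otimes\bb[t]$ if $\hgt P\le\hgt P'$, and $E(P,P')\otimes I$ otherwise. By compactness, $E(P,P')\otimes R\simeq\map(P\otimes R,P'\otimes R)$. The composite $\Gamma\to E\otimes\bb[t]\to E\otimes R$ therefore induces a colimit preserving functor
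\[
L_R\colon\Mod_\Gamma\longrightarrow\Fun(X,\Mod_R)
\]
which sends the module represented by $P$ to $P\otimes R$. Note that $\Gamma$ does not depend on $R$.

\begin{lemma}\label{lem:entries}
Suppose that $E(P,P')$ is a finite sum of modules $\Sigma^e\bb$, where $e\in\{0,1\}$ if $\hgt P\le\hgt P'$ and $e\in\{-2,-1\}$ otherwise. Then $\Gamma(P,P')$ is connective, and
\[
\pi_j\Gamma(P,P')\longrightarrow\pi_j\map(P\otimes R,P'\otimes R)
\]
is bijective for $0\le j\le n-1$. If $p=2$, one may also allow summands $\Sigma^e\ku/r$ with $r\ge2$ and the same values of $e$.
\end{lemma}

\begin{proof}
Connectivity holds because $\bb[t]$ is connective and $I$ is $2$-connective. In both cases $j-e$ lies in the corresponding range of \eqref{eq:range}, which gives bijectivity. For $p=2$ the homotopy groups of $\ku[t]$, $I$ and $R$ are torsion free, so \eqref{eq:range} remains valid modulo $r$.
\end{proof}

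We shall also need a standard fact on diagrams, cf.\ \cite{Rap}.

\begin{lemma}\label{lem:trunc}
Let $K$ be a simplicial set, $\cC$ an $\infty$-category and $m\ge1$. If $\dim K\le m$, then $h\Fun(K,\cC)\to h\Fun(K,h_m\cC)$ is full, essentially surjective and reflects isomorphisms. If $\dim K\le m-1$, it is an equivalence.
\end{lemma}

\begin{proof}
In the model of \cite[2.3.4.12]{HTT}, the map $\cC\to h_m\cC$ has the right lifting property for $\partial\Delta^j\subseteq\Delta^j$ when $j\le m+1$. Hence it has the right lifting property for $K\times\partial\Delta^i\subseteq K\times\Delta^i$ when $\dim K+i\le m+1$. The cases $i=0,1,2$ give essential surjectivity, fullness and faithfulness. Isomorphisms are detected pointwise in $h\cC$.
\end{proof}

\section{Spaces of Dynkin type}\label{sec:dynkin}

In this section $\F$ ranges over the prime fields which are $\Lambda$-algebras, including $\Q$. A compact object $T$ of $\Fun(X,\Mod_\bb)$ is a \emph{root object} if $T\otimes\F$ is indecomposable for all $\F$. Examples are the objects $T_x$ corepresenting evaluation at $x$, since $T_x\otimes\F$ has endomorphism ring $\F$.

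\begin{proposition}\label{prop:dynkin}
If $X$ is of Dynkin type, there is an equivalence
\[
\Phi\colon h_{n-1}\cC_{\Rt}(X)\longrightarrow h_{n-1}\cC_{\Ra}(X)
\]
which preserves $K$-theory, and such that $\Phi(T\otimes\Rt)\simeq T\otimes\Ra$ for every root object $T$.
\end{proposition}

By Lemma~\ref{lem:spectra}, the case $p=2$ gives Theorem~\ref{thm:finite}(1). We prepare the proof by choosing generators.

Tensoring $\Fun(X,\mathrm{Sp})\simeq\Fun(Q,\mathrm{Sp})$ with module categories identifies diagrams over $X$ with diagrams over $Q$, compatibly with extension of scalars. If $v$ is a sink of a quiver, the \emph{reflection} at $v$ replaces $Y_v$ by the fibre of $\bigoplus_{w\to v}Y_w\to Y_v$ and reverses the arrows at $v$. It is an equivalence, with inverse given by a cofibre, and it commutes with extension of scalars (\cite{BGP}, \cite{GrS}).

Let $v_1,\dots,v_N$ be vertices of $Q$, each of which is a sink after reflecting at the previous ones, and let $\sigma_1,\dots,\sigma_N$ be the reflections. Define $P_k$ by requiring that $\sigma_{k-1}\cdots\sigma_1P_k$ has value $\bb$ at $v_k$ and zero elsewhere. Then
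\[
F_k(Y):=\map(P_k\otimes R,Y)\simeq(\sigma_{k-1}\cdots\sigma_1Y)_{v_k}.
\]
By Gabriel's theorem (\cite{BGP}, see also \cite[\S4]{Lus}) the sequence can be chosen so that the following hold over every field.
\begin{enumerate}[(a)]
\item The objects $P_k\otimes\F$ are concentrated in degree zero. They are the indecomposable representations of $Q$, and their dimension vectors are distinct.
\item $\Hom(P_k\otimes\F,P_l\otimes\F)=0$ for $k>l$, and $\Ext^1(P_k\otimes\F,P_l\otimes\F)=0$ for $k\le l$.
\item The composite $\sigma_N^+\cdots\sigma_1^+$ of the classical reflection functors, defined with kernels in place of fibres, is zero.
\end{enumerate}
Statement (c) includes infinite dimensional representations, as kernels commute with filtered colimits.

\begin{lemma}\label{lem:roots}
For $1\le k,l\le N$, the module $\map(P_k,P_l)$ is a finite sum of copies of $\bb$ if $k\le l$, and of $\Sigma^{-1}\bb$ if $k>l$. Every root object is a shift of some $P_k$.
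\end{lemma}

\begin{proof}
Let $D$ be a perfect $\bb$-module such that each $D\otimes\F$ has homology in at most one degree. Then $D\otimes\Lambda$ has torsion free homology, since torsion would show up in two adjacent degrees for some $\F$. Taking $\F=\Q$, we see that this homology is $\Lambda^r$ in a single degree $e$. By the Hurewicz theorem a basis lifts to a map $\Sigma^e\bb^r\to D$. Its cofibre is bounded below and vanishes after tensoring with $\Lambda$, so $D\simeq\Sigma^e\bb^r$. The first claim now follows from (a) and (b), because path algebras are hereditary.

Let $T$ be a root object. By (a) and heredity, $T\otimes\F$ is a shift of some $P_k\otimes\F$. The index $k$ is determined by the Euler characteristics of the values of $T\otimes\F$, so it does not depend on $\F$. By the first paragraph, $\sigma_{k-1}\cdots\sigma_1T$ is a shift of $\bb$ at $v_k$ and is zero elsewhere.
\end{proof}

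Put $P_{k+N}=\Sigma P_k$ for $1\le k\le N$, and $G_R=\bigoplus_{k=1}^{2N}P_k\otimes R$. Periodicity gives $\Sigma G_R\simeq G_R$. The next lemma provides the resolutions behind a UCT; for $\KU$ and types $A$ and $D_4$ compare \cite{Bon}, \cite{MN2} and \cite{BK}.

\begin{lemma}\label{lem:resolution}
Every $Y\in\cC_R(X)$ is the cofibre of a map $G_1\to G_0$ between countable sums of objects $P_k\otimes R$ such that $[G_R,G_1]\to[G_R,G_0]$ is injective.
\end{lemma}

\begin{proof}
Choose such a sum $G_0$ and a map $G_0\to Y$ which is surjective on every $\pi_*F_k$, and let $Z$ be its fibre. Then $\pi_*F_k(Z)$ embeds in $\pi_*F_k(G_0)$, which is free over $\Lambda$ by Lemma~\ref{lem:roots}. So $\pi_*F_k(Z)$ is free, and it remains to show that $Z$ is a sum of objects $P_k\otimes R$.

For $0\le k\le N$ and any vertex $v$, the functor $(\sigma_k\cdots\sigma_1(-))_v$ is corepresented by $T\otimes R$ for a root object $T$. By Lemma~\ref{lem:roots} it is a shift of some $F_l$. Hence all values of all $\sigma_k\cdots\sigma_1Z$ have free homotopy groups, and the same is true for summands of $Z$.

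We construct summands $Z=Z^0,Z^1,\dots,Z^N$ such that $Z^{k-1}$ is the sum of $Z^k$ and shifts of $P_k\otimes R$, and such that in each of the first $k$ reflections of $Z^k$ the map into the sink is surjective on $\pi_*$. Given $Z^{k-1}$, put $V=\sigma_{k-1}\cdots\sigma_1Z^{k-1}$ and $v=v_k$, and consider $g\colon\bigoplus_{w\to v}V_w\to V_v$. The cokernel of $\pi_*g$ embeds in $\pi_{*-1}(\sigma_kV)_v$, so it is free. An $R$-module with free homotopy groups is a sum of shifts of $R$, and maps out of it are determined up to homotopy by $\pi_*$. We may therefore write $V_v\simeq V_v'\oplus C$ and $g\simeq(g',0)$, with $C$ a sum of shifts of $R$ and $\pi_*g'$ surjective. Thus $C$, placed at $v$, is a summand of $V$. Its complement defines $Z^k$. Surjectivity at the earlier steps passes to summands.

By construction $\pi_*(\sigma_N\cdots\sigma_1Z^N)=\sigma_N^+\cdots\sigma_1^+\pi_*Z^N$. These groups are free, and they vanish rationally by (c). Hence $Z^N=0$.
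\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dynkin}]
Apply Definition~\ref{def:gamma} to $P_1,\dots,P_{2N}$ with $\hgt P_k=k$. By Lemma~\ref{lem:roots}, $E(P_k,P_l)$ is free on generators of degree $0$ or $1$ if $k\le l$, and of degree $-1$ or $-2$ if $k>l$. So Lemma~\ref{lem:entries} applies to all entries. Summing them, we regard $\Gamma$ as a connective ring spectrum with $L_R\Gamma=G_R$.

Let $\cM\subseteq\Mod_\Gamma$ be the full subcategory of cofibres of maps $M_1\to M_0$ which are injective on $\pi_0$, where $M_0$ and $M_1$ are countable sums of the modules represented by the $P_k$. This category does not depend on $R$. We show that $L_R$ induces an equivalence $h_{n-1}\cM\to h_{n-1}\cC_R(X)$.

First we claim that for $M\in\cM$ the natural map
\begin{equation}\label{eq:unit}
\pi_jM\longrightarrow\pi_j\map(G_R,L_RM)
\end{equation}
is bijective for $0\le j\le n-1$. For $M_0$ and $M_1$ this follows from Lemma~\ref{lem:entries} and the compactness of $G_R$. Hence $\pi_j\map(G_R,L_RM_1)\to\pi_j\map(G_R,L_RM_0)$ is injective for $j=0$, and then for all $j$ because $\Sigma G_R\simeq G_R$. It follows that $\pi_jM_1\to\pi_jM_0$ is injective for $0\le j\le n-1$. It is also injective for $j=-1$, where both groups vanish. So in the stated range both sides of \eqref{eq:unit} are the cokernels of the maps induced by $M_1\to M_0$, which proves the claim.

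Let $M,M'\in\cM$. By \eqref{eq:unit} for $M'$, the functor $L_R$ is bijective on $\pi_j\map(M_i,M')$ for $i=0,1$ and $0\le j\le n-1$. The five lemma gives
\[
\pi_j\map(M,M')\cong\pi_j\map(L_RM,L_RM')\qquad(0\le j\le n-2).
\]
Thus $L_R$ is fully faithful on $h_{n-1}\cM$. The map $G_1\to G_0$ of Lemma~\ref{lem:resolution} therefore lifts to a map $M_1\to M_0$, which is injective on $\pi_0$ by \eqref{eq:unit}. So $L_R$ is essentially surjective.

Put $\Phi=L_{\Ra}\circ L_{\Rt}^{-1}$. It sends $P_k\otimes\Rt$ to $P_k\otimes\Ra$. By Lemma~\ref{lem:roots} every root object is an even shift of one of $P_1,\dots,P_{2N}$, which gives the claim on root objects. By \eqref{eq:unit}, $\Phi$ preserves the $\pi_0\Gamma$-module $[G_R,Y]$. After removing even shifts by means of $u$, the groups $\pi_iY_x=[\Sigma^iT_x\otimes R,Y]$, $i=0,1$, are among its summands. For $x\le y$ the canonical map $T_y\to T_x$ lies in the lowest homotopy group of $\map(T_y,T_x)=\bb$. So $\pi_iY_x\to\pi_iY_y$ is induced by $cu^j$, where $j\in\{0,1\}$ and $c$ lies in the lowest homotopy group of some $E(P_k,P_l)$. For both choices of $R$ this is the image of the same element $ct^j\in\pi_0\Gamma$. Hence $\Phi$ preserves $K$-theory.
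\end{proof}

\section{Exact triangles}\label{sec:triangles}

We obtain triangulated equivalences by applying the results above to $X\times[1]$. The idea that the category of arrows encodes the triangles goes back to \cite{Kel1} and \cite{Fra}; we need it in the following form. For a stable $\infty$-category $\cC$, consider the fully faithful functors $\iota_1,\iota_2,\iota_3\colon h\cC\to h\Fun([1],\cC)$ given by
\[
\iota_1T=(0\to T),\qquad \iota_2T=(T\xrightarrow{\mathrm{id}}T),\qquad \iota_3T=(T\to0).
\]

\begin{lemma}\label{lem:triangles}
Let $\cC$ and $\cC'$ be stable, and let $\Phi\colon h\Fun([1],\cC)\to h\Fun([1],\cC')$ be an equivalence which maps the essential image of $\iota_j$ onto the essential image of $\iota_j$ for $j=1,2,3$. Then there is a triangulated equivalence $\varphi\colon h\cC\to h\cC'$ with $\Phi\iota_1\cong\iota_1\varphi$.
\end{lemma}

\begin{proof}
There is a natural cofibre sequence
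\begin{equation}\label{eq:universal}
\iota_1T\to\iota_2T\to\iota_3T\to\iota_1\Sigma T.
\end{equation}
Mapping it into an arrow $f\colon Y\to Z$ gives
\begin{equation}\label{eq:puppe}
[\Sigma T,Z]\to[T,\fib f]\to[T,Y]\to[T,Z].
\end{equation}
We fix the sign of the last map in \eqref{eq:universal} so that \eqref{eq:puppe} is represented by the standard exact triangle $\Sigma^{-1}Z\to\fib f\to Y\to Z$. The cases $\fib f=0$, $Z=0$ and $Y=0$ show that the three maps in \eqref{eq:universal} are the universal maps from their sources into the images of $\iota_2$, $\iota_3$ and $\iota_1$, respectively.

By hypothesis there are an equivalence $\varphi$, necessarily additive, and a natural isomorphism $\alpha_1\colon\Phi\iota_1\cong\iota_1\varphi$. Since $\Phi$ preserves the three universal properties, we obtain in turn unique natural isomorphisms
\[
\alpha_2\colon\Phi\iota_2\cong\iota_2\varphi,\qquad
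\alpha_3\colon\Phi\iota_3\cong\iota_3\varphi,\qquad
\alpha_4\colon\Phi\iota_1\Sigma\cong\iota_1\Sigma\varphi
\]
which commute with the maps in \eqref{eq:universal}. Define $\xi\colon\varphi\Sigma\cong\Sigma\varphi$ by $\iota_1\xi=\alpha_4\circ(\alpha_1\Sigma)^{-1}$.

Let $\Phi(f)=(f'\colon Y'\to Z')$. Then $\Phi$ and the $\alpha_j$ identify \eqref{eq:puppe} for $(T,f)$ with \eqref{eq:puppe} for $(\varphi T,f')$, naturally in $T$. By Yoneda's lemma the last three identifications come from isomorphisms $\varphi(\fib f)\cong\fib f'$, $\varphi Y\cong Y'$ and $\varphi Z\cong Z'$. By the definition of $\xi$, the first comes from $\xi$ and the same isomorphism $\varphi Z\cong Z'$. So $(\varphi,\xi)$ takes the standard triangle of $f$ to that of $f'$. Every exact triangle is isomorphic to a standard one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=2$, and let $X$ be a point or $[1]$. Then $X\times[1]$ is of Dynkin type, so Proposition~\ref{prop:dynkin} gives an equivalence between the categories
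\[
h\cC_R(X\times[1])=h\Fun([1],\cC_R(X))
\]
for the two choices of $R$. An arrow $f$ lies in the image of $\iota_1$, $\iota_2$ or $\iota_3$ if and only if $\map(\iota_jT_x\otimes R,f)=0$ for all $x\in X$, where $j=2$, $3$ or $1$, respectively. The objects $\iota_jT_x$ and their shifts are root objects, so these conditions are preserved. Lemma~\ref{lem:triangles} yields a triangulated equivalence $\varphi\colon h\cC_{\Rt}(X)\to h\cC_{\Ra}(X)$ with $\varphi(T_x\otimes\Rt)\cong T_x\otimes\Ra$.

When $X$ is a point, Lemma~\ref{lem:spectra} gives the first statement of (2). The second follows by allowing arbitrary sums in Section~\ref{sec:dynkin}, where countability played no role.

Let $X=[1]$. The long exact sequence of a diagram $Y_0\to Y_1$ is obtained by mapping into it an exact triangle on the canonical generator of $[T_1\otimes R,T_0\otimes R]\cong\Z$. The functor $\varphi$ preserves this generator up to sign, hence preserves the triangle up to isomorphism, and hence preserves long exact sequences. The six term sequence consists of the six maps from $\pi_2Y_0$ to $\pi_0Y_0$, with its ends identified by a generator of $[\Sigma^2T_0\otimes R,T_0\otimes R]\cong\Z$. This generator too is preserved up to sign. If the sign is wrong, we compose $\varphi$ with the autoequivalence induced by the automorphism $u\mapsto-u$ of $\Z[u^{\pm1}]$. Lemma~\ref{lem:spectra} now gives $\Phi\colon\BE\to\DE$ with $\hsix\circ\Phi\cong\ksix$.

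Finally, suppose that $\hsix(c)\cong\ksix(e)$, and write $c\cong\Phi(e')$. Then $e$ and $e'$ are $\kkE$-equivalent by Theorem~\ref{thm:bonkat}, so $c\cong\Phi(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(4)]
Let $p$ be the least prime greater than $m$. Then $\Z[1/(p-1)!]=\Z[1/m!]$ and $d+1\le2m-2\le n-2$. Proposition~\ref{prop:dynkin} for a point identifies the two categories $h_{n-1}\cC_R(\mathrm{pt})$. The nerve of $X\times[1]$ has dimension $d+1$, so Lemma~\ref{lem:trunc} identifies the two categories $h\cC_R(X\times[1])$. This equivalence preserves homotopy groups pointwise and naturally. It therefore satisfies the hypothesis of Lemma~\ref{lem:triangles}, and the resulting $\varphi$ preserves $K$-theory.
\end{proof}

\section{Finitely generated $K$-theory}\label{sec:fg}

In this section $p=2$ and $\bb=\ku$. For perfect modules we can compare homotopies as well as homotopy classes.

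\begin{proposition}\label{prop:perfect}
There is an equivalence $h_2\Perf_{\Rt}\simeq h_2\Perf_{\Ra}$ which preserves the functors $\pi_0$ and $\pi_1$.
\end{proposition}

We shall use all indecomposable modules as generators. Maps between Moore modules of the same height do not satisfy the hypothesis of Lemma~\ref{lem:entries}, so we first construct a replacement for them.

\begin{lemma}\label{lem:moore}
Let $q$ be a prime. There are a connective spectral category $H_q$ with objects $1,2,\dots$ and a spectral functor $H_q\to\Mod_{\ku}$ with $k\mapsto\ku/q^k$, such that $\pi_1H_q(k,l)=0$ and the induced map $\pi_0H_q(k,l)\to\Hom(\Z/q^k,\Z/q^l)$ is bijective.
\end{lemma}

\begin{proof}
Let $\ku[z]$ be the monoid algebra over $\ku$ of $\{1,z,z^2,\dots\}$, with $z$ in degree zero. It is an $E_\infty$-ring with homotopy in even degrees. The quotient of such a ring by a non-zero-divisor admits an $E_1$-algebra structure over it (\cite[\S3]{Ang}). Choose one on $J=\ku[z]/(z-q)$.

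Consider the category of pointed sets with an endomorphism $z$, with the smash product balanced over $z$. The functor
\[
\Psi(W)=(\ku\wedge W)\otimes_{\ku[z]}J
\]
from this category to $\Mod_{\ku}$ is lax monoidal. Indeed, it is the composite of four lax monoidal functors: the inclusion of discrete objects into pointed spaces with an action of $z$, smashing with $\ku$, tensoring with the algebra $J$, and restriction of scalars.

Let $W_k=\{1,z,\dots,z^{k-1},0\}$, with $z^k=0$ the base point. Then $\Psi(W_k)\simeq\ku/q^k$. The equivariant pointed maps $W_k\to W_l$ form a copy of $W_{\min(k,l)}$, generated by $1\mapsto z^{\max(l-k,0)}$. Applying $\Psi$ to composition and evaluation gives a spectral category $H_q$ with $H_q(k,l)\simeq\ku/q^{\min(k,l)}$, acting on the modules $\Psi(W_k)$. Its $\pi_1$ vanishes. The generator of $\pi_0H_q(k,l)$ acts by $1\mapsto q^{\max(l-k,0)}$, which generates $\Hom(\Z/q^k,\Z/q^l)$, and the two groups have the same order.
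\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perfect}]
Apply Definition~\ref{def:gamma}, with $X$ a point, to the modules
\[
\ku,\qquad\ku/q^k,\qquad\Sigma\ku,\qquad\Sigma\ku/q^k
\]
of heights $1,2,3,4$, where $q^k$ runs through the prime powers. Since $\pi_1(\ku/r)=0$, multiplication by $r$ on $\ku/r$ is null. Hence
\[
\map(\ku/q^k,\ku/q^l)\simeq\Sigma^{-1}\ku/q^k\otimes\ku/q^l\simeq\ku/r\oplus\Sigma^{-1}\ku/r,\qquad r=q^{\min(k,l)}.
\]
Mapping spectra between Moore modules at different primes vanish. So each $E(P,P')$ is a sum of modules $\Sigma^e\ku$ and $\Sigma^e\ku/r$, with the following values of $e$:
\[
\begin{array}{c|cccc}
\hgt P\ \backslash\ \hgt P'&1&2&3&4\\\hline
1&0&0&1&1\\
2&-1&0,-1&0&1,0\\
3&-1&-1&0&0\\
4&-2&-1,-2&-1&0,-1
\end{array}
\]
Lemma~\ref{lem:entries} applies everywhere except in positions $(2,2)$ and $(4,4)$.

Let $E^=$ be the quotient of $E^\le$ in which all entries between different heights are zero. Let $H\to E^=$ be the identity at heights $1$ and $3$, and the disjoint union of the functors of Lemma~\ref{lem:moore} at heights $2$ and $4$. Put $\Gamma'=H\times_{E^=}\Gamma$. This changes only the exceptional entries. For such an entry $D=E(P,P')\simeq\ku/r\oplus\Sigma^{-1}\ku/r$ we have
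\[
\Gamma'(P,P')\simeq H_q(k,l)\oplus(D\otimes I).
\]
Its $\pi_0$ is $\pi_0H_q(k,l)$. By Lemma~\ref{lem:moore} this group has order $r$ and maps injectively to $\pi_0(D\otimes R)\cong\Z/r$. Its $\pi_1$ is $\pi_{-1}D\cdot t$, which maps bijectively to $\pi_1(D\otimes R)=\pi_{-1}D\cdot u$.

Thus $\Gamma'\to E\otimes R$ is bijective on $\pi_0$ and $\pi_1$ of every entry. As $\pi_*R$ is a graded principal ideal domain, every perfect $R$-module is a finite sum of the objects $P\otimes R$. So $h_2\Perf_R$ is equivalent to $h_2$ of the category of finite sums of representable $\Gamma'$-modules, which does not depend on $R$. The resulting equivalence preserves $R$ and $\Sigma R$, which corepresent $\pi_0$ and $\pi_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(2),(3)]
By Lemma~\ref{lem:spectra}, the two categories are $h\Fun(X,\Perf_R)$ for the two choices of $R$. By Proposition~\ref{prop:perfect} both map to $h\Fun(X,h_2\Perf_{\Ra})$. If $d\le2$, apply Lemma~\ref{lem:trunc} to the nerve of $X$. A unique path space is the free category on its Hasse diagram, so in that case we may apply the lemma to this one-dimensional simplicial set.
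\end{proof}

\section{Examples}\label{sec:examples}

We first use Theorem~\ref{thm:main} to recover the two computations on which the counterexamples of \cite{ERR1} rest.

\begin{example}
Let $\mathfrak e_{r,0}\colon S\mathsf M_r\hookrightarrow\mathbb I_r\twoheadrightarrow\C$ be the dimension drop extension, and let $\mathfrak e_{r,1}$ be the mapping cone extension of its quotient map. A model for $\mathfrak e_{r,0}$ has an even generator $a$ and an odd generator $b$, with $\partial a=rb$ and subcomplex $\Z b$. A model for $S\mathfrak e_{r,1}$ has even generators $x,y$ and an odd generator $z$, with $\partial z=x-ry$ and subcomplex $\Z x$.

A morphism from the first to the second kills $b$ and sends $a$ to any element of $\Z x\oplus\Z y$. Homotopies change this element by multiples of $x-ry$ and $rx$. Hence
\[
\kkE(\mathfrak e_{r,0},S\mathfrak e_{r,1})\cong(\Z x\oplus\Z y)/(x-ry,\ rx)\cong\Z/r^2.
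\]
Reversing the parities of $x,y,z$ gives a model for $\mathfrak e_{r,1}$. Its morphisms to the first complex are given by $y\mapsto\beta b$, $z\mapsto\gamma a$ and $x\mapsto r(\beta+\gamma)b$. Homotopies change $(\beta,\gamma)$ by multiples of $(r,-r)$. Hence $\kkE(\mathfrak e_{r,1},\mathfrak e_{r,0})\cong\Z\oplus\Z/r$.
\end{example}

So the nonsplitting of Bonkat's UCT is already visible in chain complexes. The next example has a nonsplit extension which no algebraic model can produce. It proves Theorem~\ref{thm:finite}(5).

\begin{example}
Let $p$ be a prime, let $\Lambda\subseteq\Q$ be a subring with $1/p\notin\Lambda$, and let $L$ be the $2p$-skeleton of the infinite lens space $B\Z/p$. For $p=2$ this is $\mathbb{RP}^4$. The reduced integral cohomology of $L$ is annihilated by $p$. On the other hand, with $\zeta=e^{2\pi i/p}$,
\[
K^0(L)\cong\Z[s]/((1+s)^p-1,\ s^{p+1}),\qquad \widetilde K^0(L)\cong\Z[\zeta]/(\zeta-1)^p
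\]
(\cite[\S2.7]{Ati}). The last group is not annihilated by $p$, which generates the ideal $(\zeta-1)^{p-1}$.

Let $Y$ be the poset of faces of a finite $2p$-dimensional simplicial complex homotopy equivalent to $L$, and let $X$ be $Y$ with a least element $0$ added. We identify $\cB(X;\Lambda)$ with diagrams of modules over the localisation $\KU_\Lambda$ by Lemma~\ref{lem:spectra}. Let $C$ be the constant diagram $\KU_\Lambda$, which corepresents evaluation at $0$. Let $V$ have value $\KU_\Lambda$ at $0$ and vanish on $Y$. The fibre of $C\to V$ is the left Kan extension of $C|_Y$, so
\begin{equation}\label{eq:lens}
\map(V,C)\simeq\fib\bigl(\KU_\Lambda\to\KU_\Lambda^{L}\bigr),\qquad [V,\Sigma C]\cong\widetilde K^0(L).
\end{equation}

Suppose that $\cB(X;\Lambda)$ is algebraic. It has countable sums, so idempotents split. Let $G$ be the sum of the objects corepresenting the evaluations. By Keller's theorem (\cite[Theorem~3.8]{Kel2}), the thick subcategory generated by $G$ is equivalent to the perfect derived category of a differential graded ring $A$, with $G$ corresponding to $A$. Then $H_*A\cong\Lambda X[u^{\pm1}]$, where $\Lambda X=\Z X\otimes_\Z\Lambda$.

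The Postnikov tower of the connective cover of $A$ consists of square-zero extensions (\cite[7.4.1.28]{HA}). The obstructions to lifting $\Z X\to H_0A$ through it lie in the Hochschild cohomology groups $\mathit{HH}^{j+2}(\Z X;H_jA)$, $j\ge1$. For odd $j$ the coefficients vanish. For even $j$ the group is the cohomology $H^{j+2}(|X|;\Lambda)$ of the nerve of $X$ (\cite{GeS}), which vanishes because the nerve is a cone. So we obtain a map $\Z X\to A$ in the homotopy category of differential graded rings.

Let $M$ be the $\Z X$-module with value $\Z$ at $0$ and zero elsewhere. It is perfect, and $H_*A$ is flat over $\Z X$. So $M\otimes^{\mathbb L}_{\Z X}A$ is a perfect $A$-module whose homology is $\Lambda[u^{\pm1}]$, concentrated at the point $0$. It must correspond to $V$, and therefore
\[
[V,\Sigma C]\cong\Hom_{D(\Z X)}(M,\Sigma C).
\]
As a complex of $\Z X$-modules, $C$ has the constant module $\underline\Lambda$ as homology in each even degree, and no odd homology. Since $X$ has a least element, $\underline\Lambda$ has projective dimension at most one. Thus $C$ is the sum of its homology modules, and $[V,\Sigma C]$ is a sum of groups
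\[
\Ext^i_{\Z X}(M,\underline\Lambda)\cong\widetilde H^{i-1}(L;\Lambda),
\]
where the isomorphism is obtained as in \eqref{eq:lens}. These groups are annihilated by $p$, which contradicts \eqref{eq:lens}. Hence $\cB(X;\Lambda)$ is not algebraic.

Both $V$ and $\Sigma C$ are determined by their $K$-theory. So for this $X$ there is not even an equivalence of ordinary categories $\cB(X)\simeq\cD(X)$ which preserves $K$-theory.
\end{example}

\section{Morphisms between extensions of Kirchberg algebras}\label{sec:aut}

We return to R{\o}rdam's class $\mathcal R$ of essential extensions $e\colon A_0\hookrightarrow A_1\twoheadrightarrow A_2$ of Kirchberg algebras in $\cN$ (\cite{Ror}), and assume that $A_1$ is stable. A morphism $(\phi_0,\phi_1,\phi_2)$ between two such extensions is \emph{full} if $\phi_0$ and $\phi_2$ are nonzero. Unitary equivalences refer to $\phi_1$ and use multiplier unitaries.

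\begin{proposition}\label{prop:aut}
Let $e_1,e_2\in\mathcal R$ be stable, and choose $c_i\in\DE$ with $\hsix(c_i)\cong\ksix(e_i)$. The full morphisms $e_1\to e_2$, up to asymptotic unitary equivalence, correspond bijectively to $\DE(c_1,c_2)$. The correspondence respects composition, and every invertible element comes from an isomorphism.

If $\ksix(e_1)$ is finitely generated, the same holds for approximate unitary equivalence, and there is an exact sequence
\[
\{1\}\longrightarrow\overline{\mathrm{Inn}}(e_1)\longrightarrow\Aut(e_1)\longrightarrow\Aut_{\DE}(c_1)\longrightarrow\{1\}.
\]
\end{proposition}

\begin{proof}
The middle algebras are separable, nuclear, stable and $\mathcal O_\infty$-absorbing, and each has exactly one non-trivial ideal. By Kirchberg's theorem (\cite{Kir}, \cite[Theorems E--G]{Gab}), every class in $\kkE(e_1,e_2)$ is represented by a full morphism, which is unique up to asymptotic unitary equivalence and can be taken to be an isomorphism if the class is invertible. The first part now follows from Theorem~\ref{thm:main}.

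Suppose that $\ksix(e_1)$ is finitely generated and that $\operatorname{Ad}w_j\circ\phi\to\psi$ pointwise for unitaries $w_j$. These maps combine to a morphism $\theta\colon e_1\to C(\mathbb N\cup\{\infty\},e_2)$. Subtract from $[\theta]$ the class of the constant family $\psi$. The difference vanishes at $\infty$, so by split exactness it lies in $\kkE(e_1,\bigoplus_je_2)$. Under Lemma~\ref{lem:spectra}, $e_1$ is a finite diagram of perfect modules and hence compact. So this group is $\bigoplus_j\kkE(e_1,e_2)$. Every component of the difference equals $[\phi]-[\psi]$, which forces $[\phi]=[\psi]$. Approximate and asymptotic unitary equivalence therefore agree for full morphisms, and the second part follows.
\end{proof}

This sequence takes the place of the one which was shown in \cite{ERR1} not to be exact. With Theorem~\ref{thm:finite}(1),(2) in place of Theorem~\ref{thm:main}, the same proof describes the ideal-preserving automorphisms of the stable, separable, nuclear, $\mathcal O_\infty$-absorbing algebras in $\cB(X)_\fg$ with primitive ideal space $X$, whenever $X$ is of Dynkin type or a unique path space.

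\end{document}
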